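\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\q}{\langle q\rangle}
\newcommand{\OK}{\operatorname{OK}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Stability of the 2D catenoid]{Bounded highest norm on a trapping surface and stability of the 2D catenoid beyond axial symmetry}
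\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the classical catenoid in $\R^{1+3}$ is nonlinearly stable, up to its
single unstable mode, under small compactly supported perturbations that are symmetric
through its center. No continuous symmetry is imposed, so waves trapped at the neck are
present. This follows from a global existence theorem, with uniformly bounded highest
norm, for quadratic quasilinear wave equations with null structure on a surface with two
ends. Near the light cone we use the normal form of Cheng, Li and Xu. Near the neck the
scaling field is exactly critical, and we control it by a second energy, one derivative
below the usual one, together with the RAGE theorem.
\end{abstract}

\maketitle

\section{introduction}
Let $M=\R_\rho\times\mathbb S^1_\theta$ carry the metric $d\rho^2+r^2d\theta^2$, where
$r=\sqrt{1+\rho^2}$. This surface has two asymptotically Euclidean ends and a closed
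geodesic at $\rho=0$. On $M$ we study the quasilinear wave equation
\begin{align}\label{eq}
\begin{cases}
\pa_t^2u+Hu=-D_i^*\bigl(\N_i(Du)\bigr),\qquad t>0,\\
u|_{t=0}=f_0,\quad \pa_tu|_{t=0}=f_1+a\chi .
\end{cases}
\end{align}
Here $H=-\Delta+V$, the potential $V(\rho)$ is smooth with $\pa_\rho^kV=O(r^{-4-k})$, and
\[
D=(D_0,D_1,D_2,D_3)=(\pa_t,\ \pa_\rho,\ r^{-1}\pa_\theta,\ r^{-2}).
\]
The operator $D_i^*$ is the formal adjoint of $D_i$, and repeated indices run from $0$ to $3$.
The function $\N(p)=O(|p|^3)$ is smooth near $0\in\R^4$ and its subscripts denote partial
derivatives, so the nonlinearity begins with quadratic terms. We impose the null condition
\begin{align}\label{null}
\N(p_0,p_1,p_2,0)=Q(p)\Psi(p_0,p_1,p_2),\qquad Q(p)=-p_0^2+p_1^2+p_2^2,
\end{align}
with $\Psi$ smooth. In the data, $a$ is a real parameter and $\chi(\rho)\ge0$ is a fixed
nonzero even bump function supported in $|\rho|\le1$.

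We work in a class $\cS$, which consists either of all functions on $M$ or of those invariant
under $\iota(\rho,\theta)=(-\rho,\theta+\pi)$. In the second case $V$ is assumed even in $\rho$
and $\N$ even in $p_1$, so that \eqref{eq} preserves $\cS$. Our spectral assumption is that
\begin{align}\label{spec}
\begin{aligned}
&\text{on $\cS$, $H$ has at most one negative eigenvalue, counted with multiplicity,}\\
&\text{and $Hw=0$, $w\in\cS$, $\na w\in L^2$, $r^{-2}w\in L^2$ imply $w=0$.}
\end{aligned}
\end{align}
For example, \eqref{spec} holds without any symmetry if $V\ge0$ and $V\not\equiv0$.
Write $\pa=(D_0,D_1,D_2)$ and $Z^\al=\pa_\theta^{\al_1}(t\pa_t+\rho\pa_\rho)^{\al_2}$.

\begin{thm}\label{thm:main}
Assume \eqref{null} and \eqref{spec}. There is $N_0$, depending only on $V$, with the following
property. Let $N\ge N_0$, $K=\lfloor\frac{N-3}{10}\rfloor$, $R\ge1$ and $\delta>0$. If
$f_0,f_1\in\cS$ are smooth and supported in $\{|\rho|\le R\}$, and
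$\varepsilon=\|f_0\|_{H^{N+1}}+\|f_1\|_{H^N}$ is small enough, then for some $a$ with
$|a|\le C\varepsilon$ the problem \eqref{eq} has a global smooth solution, and
\begin{align}\label{bound}
\sup_{t\ge0}\sum_{|\beta|+K|\al|\le N}\|D\pa^\beta Z^\al u(t)\|_{L^2(M)}\le C\varepsilon .
\end{align}
The solution decays:
\begin{align}\label{decay}
\langle t\rangle^{\frac12}\|Du\|_{L^\infty}+\langle t\rangle^{\frac12-2\delta}\|u\|_{L^\infty}
+\langle t\rangle^{1-2\delta}\|Du\|_{L^\infty(|\rho|\le R)}\le C\varepsilon .
\end{align}
If $H\ge0$ on $\cS$, one can take $a=0$. Otherwise $a$ is determined by \eqref{bound}, and it is a
Lipschitz function of $(f_0,f_1)$ for the $H^1\times L^2$ norm.
\end{thm}

On the flat plane, global existence under the null conditions is due to Alinhac \cite{Al}, whose
ghost weight argument lets the highest norm grow like a small power of $t$. This growth was
excluded by Cai, Lei and Masmoudi \cite{CLM} for a special class of equations, and by Dong,
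LeFloch and Lei \cite{DLL} in general. Cheng, Li and Xu \cite{CLX} found a proof for strong null
forms that avoids the Lorentz boosts and rests on a normal form, and Li \cite{Li} extended it to
all null forms. Much less is known in two dimensions once the geometry is nontrivial. The global
results \cite{WY,Ya} on curved backgrounds are three dimensional. Hou, Yin and Yuan
\cite{HYY1,HYY2} treated the exterior of a planar obstacle, with flat metric and no trapping.
As noted in \cite{HY}, the slow local decay in the plane makes the scaling field hard to use.

Our main motivation is the equation of timelike minimal hypersurfaces in Minkowski space. The
plane is stable \cite{Br,Lin}. The next stationary solution is the catenoid, which has one
unstable mode, and the problem is to show that this mode is the only obstruction to stability.
For the classical catenoid in $\R^{1+3}$, Krieger and Lindblad \cite{KL} followed axially symmetric
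perturbations until they reach the neck. Donninger, Krieger, Szeftel and Wong \cite{DKSW} proved
codimension one stability under perturbations that are axially symmetric and even. Under that
symmetry the equation has one space variable and the trapping at the neck is invisible. For the
$n$-dimensional catenoid the symmetry was removed by L\"uhrmann, Oh and Shahshahani \cite{LOS} when
$n\ge5$, by Tang \cite{Ta} when $n=4$, and by Oh and Shahshahani \cite{OS} when $n=3$. To our
knowledge, for $n=2$ there has been no global result beyond axial symmetry.

The catenoid and its unit normal are
\[
X=(r\cos\theta,\ r\sin\theta,\ \operatorname{arsinh}\rho),\qquad
\mathbf n=r^{-1}(\cos\theta,\ \sin\theta,\ -\rho).
\]
The induced metric is that of $M$. Fix $\mu\in\R$ and describe nearby hypersurfaces by
\begin{align}\label{Phi}
\Phi=(t+\mu u,\ X+u\,\mathbf n):\ [0,\infty)\times M\to\R^{1+3}.
\end{align}
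The choice $\mu=0$ is the normal graph. For $\mu=1$ the ends are described in the light cone
gauge of membrane theory \cite{BH}. Since $X\circ\iota=-X$ and $\mathbf n\circ\iota=-\mathbf n$,
invariance of $u$ under $\iota$ says that the surface is symmetric through the origin.

\begin{thm}[Stability of the catenoid]\label{thm:cat}
Let $\mu\in\R$, $N\ge N_0$, $R\ge1$ and $\delta>0$. Let $f_0,f_1$ be smooth, invariant under
$\iota$, supported in $\{|\rho|\le R\}$ and small in $H^{N+1}\times H^N$. There is a number $a$,
depending in a Lipschitz way on $(f_0,f_1)$, such that the data $(f_0,f_1+a\chi)$ launch a global
smooth timelike immersion \eqref{Phi} with vanishing mean curvature. It converges to the catenoid,
and \eqref{bound} and \eqref{decay} hold.
\end{thm}

\begin{rem}
Angular modes of every order are allowed in Theorem \ref{thm:cat}. The one remaining symmetry
serves to exclude the zero modes generated by translations. Removing it would require a
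modulation analysis for modes that are not square integrable. We do not carry this out, and
the problem with no symmetry at all remains open.
\end{rem}

\begin{rem}
On the ends, the quadratic part of the equation for \eqref{Phi} is
$\mu\,\pa_t(|\pa_tu|^2-|\na u|^2)+\mu\,\pa_tu\,\square u$, a strong null form in the sense of
\cite{CLX}. It vanishes for $\mu=0$, and then Section \ref{s5} is not needed. In effect that
parametrization has already carried out the normal form.
\end{rem}

Here is an outline of the proof of Theorem \ref{thm:main}, in the notation of Section \ref{s2}.

Step 1. Energy estimate on dyadic intervals. We show that the energy of $v=\pa_t^lZ^\al u$ changes
on $[\tau,4\tau]$ by a negative power of $\tau$. The ghost weight is used separately, to bound the
good derivatives on one such interval.

Step 2. Normal form near the light cone. The quadratic terms leave a main piece
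$\iint\sigma\,\pa_+w\,\pa_-v$ with $\sigma=O(t^{-1/2})$, for which the ghost weight gives no gain
in $\tau$. Following \cite{CLX}, we integrate by parts in $\pa_+$ and use
\begin{align}\label{pm}
\pa_+\pa_-=P+\pa_2^2+\rho r^{-2}\pa_1-V
\end{align}
to substitute the equation a second time. This raises the degree of the term and gains $\tau^{-1/2}$.

Step 3. Decay near the neck. The commutator of $H$ with the scaling field is linear and not small.
Moreover $H$ has a zero energy solution that grows like $\log r$, so the energy $E$ alone gives no
power of local decay. We introduce a norm $B$ one derivative below $E$ and obtain the local bound
$t^{-1}(B+E)$. The resulting inequality for $B$ is critical, of the type $B'\le CB/t$, and the RAGE
theorem makes the constant small on average.

Step 4. Trapping. We use a crude local energy estimate which loses derivatives. The loss is
absorbed by counting each $Z$ as $K$ derivatives. Hierarchies of this kind go back to \cite{KSS,MS}.

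Step 5. The unstable mode. We choose $a$ by a shooting argument, as in \cite{CMM,LOS}.

Section \ref{s2} contains the linear lemmas and the decay estimates. Theorem \ref{thm:cat} is
deduced from Theorem \ref{thm:main} in Section \ref{s3}, and the latter is proved in Sections
\ref{s4} and \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection*{Notation}
The norm and inner product of $L^2(M)$ are $\|\cdot\|$ and $(\cdot,\cdot)$, and
$\langle s\rangle=\sqrt{1+s^2}$. Put $\pa_i=D_i$ for $i\le2$, and
\begin{gather*}
P=\pa_t^2+H,\qquad \Omega=\pa_\theta,\qquad S=t\pa_t+\rho\pa_\rho,\\
q=|\rho|-t,\qquad \pa_\pm=\pa_t\pm(\sgn\rho)\pa_\rho,\qquad T=(\pa_+,\pa_2,D_3).
\end{gather*}
We call the components of $T$ good derivatives. For $p\in\R^4$ we set likewise
$p_\pm=p_0\pm(\sgn\rho)p_1$ and $p_T=(p_+,p_2,p_3)$. The letter $\La$ denotes an operator
$\pa^\beta Z^\al$, whose \emph{order} is $|\La|=|\beta|+K|\al|$. The letter $\Ga$ denotes one of the
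special form $\pa_t^lZ^\al$, and these preserve $\cS$. Note that $3\le N-10K\le12$.

The constants are chosen in the following order. Lemma \ref{LED} provides $\gamma\in(0,\frac1{12}]$,
depending only on $V$. We take $N_0$ so that $K\ge14$ and $\frac2{K-1}\le\frac\gamma4$, and we may
assume $\delta\le\frac\gamma8$. Then we choose $\kappa$ small, $t_0\ge R$ large, and finally
$\varepsilon$ small. The constants implied by $\lesssim$ do not depend on $t_0$ or $\varepsilon$.

We translate time so that the data are posed at $t=t_0$. This replaces $S$ by $S+t_0\pa_t$ and only
changes $C$ in \eqref{bound}. By finite speed of propagation $u$ is supported in $|\rho|\le t$.
We always write $I=[\tau,\tau']$ with $t_0\le\tau<\tau'\le4\tau$. Let
\[
\cI=\{|\rho|\le\kappa t\},\qquad\cW=\{\kappa t\le|\rho|\le t\},\qquad
\cW_I=\cW\cap\{t\in I\}.
\]
Let $\zeta$ be a smooth even cutoff in $\rho/(\kappa t)$, equal to $1$ on $\cI$ and to $0$ for
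$|\rho|\ge2\kappa t$.

If $H$ has a negative eigenvalue $-\lambda^2$ on $\cS$, $\lambda>0$, let $\phi$ be the normalized
eigenfunction. It is the ground state of $H$, so it is positive, independent of $\theta$ and
exponentially decaying. If there is no such eigenvalue, put $\phi=0$.

\begin{lem}[Free waves]\label{free}
For $w\in\cS$,
\begin{align}\label{coer}
\|w\|_\cH^2:=(Hw,w)+2\lambda^2(w,\phi)^2\sim\|\na w\|^2+\|r^{-2}w\|^2\gtrsim\|r^{-\frac32}w\|^2 .
\end{align}
Call $\psi$ a \emph{free wave} if $P\psi=0$, $\psi(t)\in\cS$ is orthogonal to $\phi$, and the conserved
energy $\|\pa_t\psi\|^2+\|\psi\|_\cH^2$ is at most $1$. There is a function $\epsilon(\tau)\to0$,
$\tau\to\infty$, such that every free wave satisfies
\begin{align}\label{rage}
\int_I\|r^{-2}\psi\|\,dt\le\epsilon(\tau)\,\tau .
\end{align}
\end{lem}
\begin{proof}
The map $\mathbf n$ sends $M$ conformally onto $\mathbb S^2$ minus the poles, and it pulls the area
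form back to $r^{-4}$ times that of $M$. Hence $\|\na w\|^2+\|r^{-2}w\|^2=\|w\|_{H^1(\mathbb S^2)}^2$.
Points have zero capacity, so $C_c^\infty(M)$ is dense for this norm. The map $w\mapsto r^{-2}w$ is
compact into $L^2(M)$ by Rellich's theorem. The last inequality in \eqref{coer} follows from
$H^1\subset L^6$ and $r\in L^{3/2}(\mathbb S^2)$. On $\phi^\perp$ the form $(Hw,w)$ is nonnegative and is a
compact perturbation of the squared norm. A null vector would solve $Hw=c\phi$ with
$c=-\lambda^2(w,\phi)=0$, so it vanishes by \eqref{spec}. Thus the form is coercive on $\phi^\perp$,
which gives \eqref{coer}.

The operator $H$ has no positive eigenvalue, because each Fourier mode reduces to a Schr\"odinger
operator on $\R$ with integrable potential, see \eqref{1d}. By \eqref{spec} it has no zero eigenvalue on
$\cS$. So the unitary group $U(t)$ of free waves has purely continuous spectrum. For such a group and any
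compact operator $C$, the RAGE theorem states that $L^{-1}\int_0^L\|CU(t)x\|^2dt\to0$ as $L\to\infty$,
uniformly for $\|x\|\le1$; see \cite[Theorem XI.115]{RS}. Apply it with
$C(\psi,\pa_t\psi)=r^{-2}\psi$.
\end{proof}

\begin{lem}[Local energy with loss]\label{LED}
There is $\gamma\in(0,\frac1{12}]$, depending only on $V$, with the following property. If $w$ is smooth on
$I\times M$, supported in $|\rho|\le t$, and
\[
\sup_I\|D\pa_t^lw\|+\tau^{\frac14}\|P\pa_t^lw\|_{L^2(I\times M)}\le1\qquad(l=0,1),
\]
then $\|r^{-2}\pa_tw\|_{L^2(I\times M)}\lesssim\tau^{\frac12-\gamma}$.
\end{lem}
\begin{proof}
Under conjugation by $r^{1/2}$, the operator $P$ acts on the $k$-th Fourier mode as
\begin{align}\label{1d}
\pa_t^2-\pa_\rho^2+k^2r^{-2}+V_0,\qquad |V_0|+r|V_0'|\lesssim r^{-2}.
\end{align}

\emph{High modes.} Let $\psi$ be $r^{1/2}$ times the $k$-th mode of $\pa_tw$. Use the multiplier
$x\pa_\rho\psi+\frac12x'\psi$ with $x=\rho/r$. The space-time integrand it produces is
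\[
r^{-3}|\pa_\rho\psi|^2+\bigl(k^2\rho^2r^{-5}-\tfrac12xV_0'-\tfrac14x'''\bigr)|\psi|^2 .
\]
The last two coefficients are $O(r^{-3})$, and for every $s>0$,
\[
\int r^{-3}|\psi|^2d\rho\le s\int r^{-3}|\pa_\rho\psi|^2d\rho+C_s\int\rho^2r^{-5}|\psi|^2d\rho .
\]
So for $|k|\ge k_0$ the integrand controls $r^{-3}|\psi|^2$ after integration in $\rho$. Summed over these
$k$, the boundary and source terms are $\lesssim1+\|P\pa_tw\|_{L^1(I;L^2)}\lesssim\tau^{1/4}$. Thus the
high modes contribute $O(\tau^{1/8})$.

\emph{Low modes.} Let $\vartheta(t)$ be a cutoff on the scale $\ell=\tau^{5/6}$, supported in $I$ and equal
to $1$ at distance at least $\ell$ from its endpoints. The region $\vartheta\ne1$ contributes
$O(\ell^{1/2})=O(\tau^{5/12})$. By the support condition $\|w\|\lesssim\tau$, so
$\|P(\vartheta w)\|_{L^2_{t,x}}\lesssim\tau^{-1/4}$. Fix $|k|<k_0$. Let $\psi(\xi,\rho)$ and $f(\xi,\rho)$ be
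the time Fourier transforms of $r^{1/2}$ times the $k$-th modes of $\vartheta w$ and $P(\vartheta w)$. As in
\cite{Da} we use an energy in the radial variable. By \eqref{1d}, the function
$y=(|\pa_\rho\psi|^2+(\xi^2+r^{-2})|\psi|^2)^{1/2}$ satisfies
\[
|\pa_\rho y|\lesssim\frac{r^{-2}}{|\xi|+r^{-1}}\,y+|f| .
\]
The coefficient has integral $O(\log(2+|\xi|^{-1}))$, and $y=f=0$ for $|\rho|\ge4\tau$. Gronwall's inequality gives
\[
|\xi|\sup_\rho|\psi|\lesssim(1+|\xi|^{-1})^{C_0}\,\tau^{\frac12}\|f\|_{L^2(d\rho)} .
\]
So the frequencies $|\xi|\ge\tau^{-\gamma}$ contribute $O(\tau^{C_0\gamma+1/4})$. The remaining ones contribute at
most $\tau^{-\gamma}\|r^{-2}w\|_{L^2(I\times M)}\lesssim\tau^{1/2-\gamma}$. Take
$\gamma=\min(\frac1{12},\frac1{4C_0+4})$.
\end{proof}

For the rest of this section $u$ is a smooth solution on $[t_0,t_*]$, and
\begin{align}\label{boot}
E(t)=\sum_{|\La|\le N}\|D\La u(t)\|,\qquad\eta=t_0^{10}\varepsilon,\qquad
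Y=\eta+\sup_{[t_0,t_*]}E\le\varepsilon_1,
\end{align}
where $\varepsilon_1$ is small and independent of $t_0$.

We record the commutation rules. The commutator $[S,D_i]$ is $D_i$ times a symbol of order $0$ in $\rho$. For
$i=2,3$, $[\pa_1,D_i]$ is $D_i$ times a symbol of order $-1$. The other commutators among $\Omega,S,D_i$
vanish, and $[S,\pa_\pm]=-\pa_\pm$. So reordering a product never raises its order, and good derivatives stay good.
Next, $PS=(S+2)P+\cR$, where $\cR$ denotes any operator of the form
\[
\cR=c_1r^{-2}\pa_2^2+c_2r^{-3}\pa_1+c_3r^{-4}
\]
with symbols $c_i(\rho)$ of order $0$. This class is stable under $[S,\cdot\,]$. Let $\hat\La$ be $\La$ with $S$
replaced by $S+2$. Then
\begin{align}\label{com}
P\La u=h_\La-\hat\La D_i^*\N_i(Du),\qquad
|h_\La|\lesssim\sum_{|\La'|<|\La|}\bigl(r^{-1}|\pa^2\La'u|+r^{-2}|D\La'u|\bigr),
\end{align}
and for $\Ga=\pa_t^lZ^\al$ we have more precisely
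\begin{align}\label{hG}
h_\Ga=\sum_{|\al'|<|\al|}\cR\,\pa_t^lZ^{\al'}u .
\end{align}
The nonlinear part of \eqref{com} is a sum of terms
\begin{align}\label{prod}
c(\rho,Du)\,D\La_0u\cdots D\La_ku,\qquad k\ge1,\quad\textstyle\sum_i|\La_i|\le|\La|+1,
\end{align}
with $c$ bounded. All factors but one have order at most $\frac{N+1}2<N-3K$. We call such factors \emph{low}.

\begin{lem}[Elliptic regularity]\label{ell}
Let $n\le N$, and let $\xi$ be either $1$ or $\zeta$. With a constant independent of $\kappa$,
\[
\sum_{|\La|\le n}\|\xi D\La u\|\lesssim\sum_{|\Ga|\le n}\|\xi D\Ga u\|+\|\na\xi\|_{L^\infty}E .
\]
\end{lem}
\begin{proof}
Write $\La u$ as $k$ spatial derivatives of $w=\Ga u$, and induct first on $|\al|$ and then on $k$. On a unit ball,
$\|\na w\|_{H^k}$ is controlled by $\|\Delta w\|_{H^{k-1}}+\|\na w\|_{L^2}$ on the doubled ball. Multiply by the value
of $\xi$ at the center and sum, which costs $\|\na\xi\|_{L^\infty}E$. In $\Delta w=\pa_t^2w+Vw-Pw$ the first two terms
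involve fewer spatial derivatives, and so do the components $\pa_tw$ and $D_3w$ of $Dw$. The term $h_\Ga$ has smaller
$|\al|$. By the Sobolev inequality the terms \eqref{prod} are $O(Y)$ times the left-hand side and can be absorbed.
\end{proof}

In $\cW$ we use the pointwise quantities
\[
e_n=\sum_{|\La|\le n}\bigl(|D\La u|+\q^{-1}|\La u|\bigr),\qquad e=e_N,\qquad g=\sum_{|\La|\le N}|T\La u| .
\]
Hardy's inequality in $\rho$ and the support condition give $\|e\|_{L^2(\cW)}\lesssim E$.

Use $(p_-,p_T)$ as coordinates on $\R^4$, and write $\N_\pm=\pa\N/\pa p_\pm$. By \eqref{null}, $\N$ vanishes on the line
$p_T=0$. Hence $\N_-=O(|p||p_T|)$, and all higher derivatives of $\N$ in $p_-$ alone are $O(|p_T|)$. In $\cW$ the
nonlinearity is $\pa_-\N_-+\pa_+\N_++\pa_2\N_2$, up to terms with a coefficient $O(t^{-1})$. So there its contribution to
\eqref{com} is bounded by a sum of
\begin{align}\label{nullterms}
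\bigl(|T\La_0u||\pa^2\La_1u|+|T\pa\La_0u||D\La_1u|+t^{-1}|D\La_0u||D\La_1u|\bigr)\prod_{2\le i\le k}|D\La_iu|,
\qquad\textstyle\sum_i|\La_i|\le|\La| .
\end{align}

\begin{lem}[Decay near the light cone]\label{cone}
Put $[\La]=\q|\pa^2\La u|+t|T\pa\La u|+t\q^{-1}|T\La u|$. In $\cW$,
\begin{align}
[\La]&\lesssim e,&&|\La|\le N-K,\label{c1}\\
|D\La u|+[\La]&\lesssim Yt^{-\frac12}\q^{-\frac12},&&|\La|\le N-3K,\label{c2}\\
|\pa^3\La u|&\lesssim Yt^{-\frac12}\q^{-\frac52},&&|\La|\le K,\label{c3}\\
|P\La u|&\lesssim t^{-\frac12}\q^{-\frac12}g+t^{-1}e,&&|\La|\le N-1 .\label{c4}
\end{align}
\end{lem}
\begin{proof}
For $f$ supported in $|\rho|\le t$ and $s=0,1$, integration in $\rho$ and the Sobolev inequality in $\theta$ give
\begin{align}\label{sob}
t\q^s|f|^2\lesssim\sum_{k\le1}\bigl(\|\Omega^kf\|_{L^2(\cW)}^2+\|\q^s\pa_1\Omega^kf\|^2_{L^2(\cW)}\bigr).
\end{align}
With $s=0$ this shows $e_n\lesssim Yt^{-1/2}$ for $n\le N-K-1$. Let $X_n=\sum_{|\La|\le n}\q|\pa^2\La u|$. From
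\begin{align}\label{S}
2S=(t+|\rho|)\pa_++(t-|\rho|)\pa_-
\end{align}
and $\pa_2=r^{-1}\Omega$ we get $[\La]\lesssim e_{n+K}+X_n$ for $|\La|\le n$. We also have the inequality of Klainerman and
Sideris \cite{KS},
\begin{align}\label{KS}
\q|\pa^2w|\lesssim|\pa^2w|+\sum_{|\al|\le1}|DZ^\al w|+t|Pw| .
\end{align}
Indeed, second derivatives that contain $\pa_2$ are handled by $\Omega$, the derivative $\pa_+\pa_-w$ by \eqref{pm}, and
$\pa_\pm^2w$ by applying $\pa_\pm$ to \eqref{S}.

Take $w=\La u$ with $|\La|\le n\le N-K$. In \eqref{nullterms}, the terms with $k\ge2$ have two low factors and are
$O(t^{-1}e_{n+1})$. Therefore
\[
X_n\lesssim e_{n+K}+\sum_{i+j\le n}e_{i+K}X_j .
\]
For $n\le N/2$ the sum is absorbed, so that $X_n\lesssim e_{n+K}\ll1$. For general $n$, a term with $i\le n/2$ is absorbed,
and in the other terms $X_j\lesssim1$. Thus $X_n\lesssim e_{n+K}$, which proves \eqref{c1}. Now \eqref{sob} with $s=1$, applied
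to $D\La u$ and $\q^{-1}\La u$, gives $e_n\lesssim Yt^{-1/2}\q^{-1/2}$ for $n\le N-2K$. This proves \eqref{c2}.

If $|\La|\le K+1$, then \eqref{c2}, \eqref{com} and \eqref{nullterms} give $t|P\La u|\lesssim Yt^{-1/2}\q^{-3/2}$. So
\eqref{c3} follows from \eqref{KS} applied to $w=\pa\La u$. For \eqref{c4}, insert \eqref{c2} for the low factors in
\eqref{nullterms}.
\end{proof}

For $v=\La u$ we collect the terms of highest order in the operator
\[
\bP v=Pv+D_i^*\bigl(\N_{ij}(Du)D_jv\bigr),\qquad\text{and write}\qquad\bP v=h_\La+F_\La .
\]
The terms of $F_\La$ have the form \eqref{prod}, \eqref{nullterms}. For $|\La|\ge1$, none of their factors carries all of $\La$.

\begin{lem}[Null structure]\label{struct}
Let $v=\La u$ with $|\La|\le N$. In $\cW$,
\begin{align}
F_\La&=\sum\sigma\,\pa_+w+O\bigl(t^{-1}\q^{-1}g+t^{-\frac32}e\bigr),\label{s1}\\
(\pa_t\N_{ij})D_ivD_jv&=\sigma\,\pa_+v\,\pa_-v
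+O\bigl(t^{-\frac12}\q^{-\frac32}g^2+t^{-1}\q^{-1}ge+t^{-\frac32}e^2\bigr),\label{s2e}\\
|\N_{ij}(Du)p_ip_j'|&\lesssim t^{-\frac12}\bigl(|p_T||p'|+|p||p'_T|\bigr)+t^{-1}|p||p'|\qquad(p,p'\in\R^4).\label{s3e}
\end{align}
The sum is finite, each $w$ is $\La'u$ with $|\La'|\le N$, and each $\sigma$ satisfies
\begin{align}\label{sigma}
|\sigma|+\q|\pa\sigma|+t|T\sigma|\lesssim t^{-\frac12}\q^{-\frac32}.
\end{align}
\end{lem}
\begin{proof}
Inequality \eqref{s3e} holds because $|\N_{ij}|\lesssim|Du|\lesssim t^{-1/2}$ and $|\N_{--}|\lesssim|Tu|\lesssim t^{-1}$. The
coefficients $\sigma$ will be constant multiples of $\pa^\beta u$ with $2\le|\beta|\le K+1$. These satisfy \eqref{sigma} by
\eqref{c2}, \eqref{c3} and \eqref{S}.

Consider the terms \eqref{nullterms} of $F_\La$. By \eqref{c1} and \eqref{c2}, a term belongs to the remainder in \eqref{s1} if it
has the coefficient $t^{-1}$, or if $k\ge2$, or if all $|\La_i|\le N-K$. The other terms come from the cubic Taylor polynomial of
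$\N$. They are constant multiples of
\[
\pa_i\bigl(\N_{ijk}(0)\,D_jf\,D_kw'\bigr),\qquad f=\pa^\beta u,\quad1\le|\beta|<K,\qquad w'=\La'u,\quad|\La'|\le N-1,
\]
with $i\le2$. A term in which a good derivative falls on $f$, or $D_3$ falls on $w'$, is $O(t^{-3/2}e)$. A term in which $\pa_+$
falls on $w'$ has the form $\sigma\pa_+w$, up to $O(t^{-3/2}e)$. Since $Q=-p_+p_-+p_2^2$, condition \eqref{null} excludes the
monomials $p_-^3$ and $p_2p_-^2$. So the only term left is $\pa_-f\,\pa_2^2w'$. By \eqref{pm} and \eqref{c4},
\[
\pa_2^2w'=\pa_+\pa_-w'+O\bigl(t^{-\frac12}g+t^{-1}e\bigr),
\]
and \eqref{s1} follows.

Finally, $\pa_t\N_{ij}=\N_{ijk}(Du)D_k\pa_tu$. In the contribution of $\N_{ijk}(0)$, the terms containing $T\pa_tu$ or $D_3v$ are
$O(t^{-3/2}e^2)$, and those containing $Tv$ twice are $O(t^{-1/2}\q^{-3/2}g^2)$. What remains is a multiple of
$\pa_-\pa_tu\,\pa_+v\,\pa_-v$. The difference $\N_{ijk}(Du)-\N_{ijk}(0)$ is $O(|Du|)$, and its component $\N_{---}$ is $O(|Tu|)$.
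So its contribution belongs to the remainder in \eqref{s2e}.
\end{proof}

Let $\mathbf g=\operatorname{diag}(-1,1,1,r^4V)+(\N_{ij}(Du))$, so that $\bP=D_i^*\mathbf g_{ij}D_j$. The current
$J^i=-\mathbf g_{ij}D_jv\,\pa_tv+\frac12\delta_0^i\,\mathbf g_{jk}D_jvD_kv$, $i\le2$, satisfies
\begin{gather}
\operatorname{div}_{t,x}J=\bP v\,\pa_tv+\tfrac12(\pa_t\N_{ij})D_ivD_jv,\label{div}\\
\cE[v]:=\int_MJ^0=\tfrac12\bigl(\|\pa_tv\|^2+(Hv,v)\bigr)+O(Y)\|Dv\|^2 .\label{en}
\end{gather}

\begin{lem}[Ghost weight]\label{ghost}
We have $G:=\|\q^{-\frac12-\delta}g\|_{L^2(\cW_I)}\lesssim Y$. For every free wave,
$\|\q^{-\frac12-\delta}T\psi\|_{L^2(\cW_I)}\lesssim1$.
\end{lem}
\begin{proof}
Let $v=\La u$. Following \cite{Al}, multiply \eqref{div} by
$\Theta=(1-\zeta)\int_{-\infty}^q\langle s\rangle^{-1-2\delta}ds$ and integrate over $I\times M$. Since
$|\pa\zeta|\lesssim t^{-1}$,
\[
\iint(1-\zeta)\q^{-1-2\delta}\bigl(J^0-(\sgn\rho)J^1\bigr)=\iint\Theta\operatorname{div}J+O(Y^2).
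\]
By \eqref{s3e},
\[
J^0-(\sgn\rho)J^1=\tfrac12\bigl((\pa_+v)^2+(\pa_2v)^2+Vv^2\bigr)+O\bigl(t^{-\frac12}ge+t^{-1}e^2\bigr).
\]
The last inequality of \eqref{coer} holds for all functions, and it gives
$\|D_3v\|_{L^2(|\rho|\ge\kappa t)}\lesssim t^{-1/2}\|Dv\|$. So $Vv^2$ and $(D_3v)^2$ contribute $O(Y^2)$. So does the part of
$\cW$ where $\zeta\ne0$, because $\q\sim t$ there. By \eqref{com} and Lemma \ref{struct},
$|\operatorname{div}J|\lesssim t^{-1/2}\q^{-1}ge+t^{-1}e^2$. Summing over $\La$ gives $G^2\lesssim Y^2+YG$. For a free wave the
same computation applies with $\N=0$.
\end{proof}

We turn to the interior. With $\pi=\pa_tu-\N_0(Du)$, the equation reads
\[
\pa_tu=\pi+\N_0,\qquad\pa_t\pi=-Hu-\sum_{i\ge1}D_i^*\N_i .
\]
For $|\al|\le10$ put $u_\al=Z^\al u$ and $\pi_\al=\Omega^{\al_1}(S+1)^{\al_2}\pi$. We have
$(S+2)D_1^*=D_1^*(S+1)+D_3^*c$, and $(S+2)D_i^*=D_i^*(S+c)$ for $i=2,3$, where each $c(\rho)$ is a symbol of order $0$. Therefore
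\begin{align}\label{sys}
\pa_tu_\al=\pi_\al+n_0^\al,\qquad\pa_t\pi_\al=-Hu_\al+h_{Z^\al}-\sum_{i\ge1}D_i^*n_i^\al .
\end{align}
Here $n_i^\al=\Omega^{\al_1}(S+1)^{\al_2}\N_i$ for $i=0,1$, while $n_2^\al$ and $n_3^\al$ are combinations of the $Z^{\al'}\N_j$,
$|\al'|\le|\al|$, with bounded coefficients. Define
\[
B(t)=\max_{|\al|\le10}\ \sup\bigl\{(\pi_\al,\psi)-(u_\al,\pa_t\psi):\ \psi\text{ a free wave}\bigr\},\qquad\tilde B=B+E .
\]
The components of $u_\al$ and $\pi_\al$ along $\phi$ are $O(E)$. Hence
\begin{align}\label{weak}
\|u_\al\|\lesssim\tilde B,\qquad|(\pi_\al,\psi)|\lesssim\tilde B\,\|\psi\|_\cH\quad\text{for all }\psi\in\cS .
\end{align}

\begin{lem}[Decay in the interior]\label{int}
We have
\begin{gather}
\sum_{|\La|\le N-K+1}\|\zeta D\La u\|+\sum_{|\Ga|\le N}\|r^2h_\Ga\|\lesssim t^{-1}\tilde B,\label{i1}\\
r^{\frac12}|D\La u|+t^{\frac12}|D\pa_t\La u|\lesssim t^{-1}\tilde B\qquad\text{in }\cI,\quad|\La|\le N-3K .\label{i2}
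\end{gather}
\end{lem}
\begin{proof}
Let $\cM$ be the first sum in \eqref{i1}. In this proof $C$ is independent of $\kappa$, and $C_\kappa$ may depend on it. We claim
that for $|\Ga|\le N-K+1$,
\begin{align}\label{claim}
\|\zeta D\Ga u\|\le C(\kappa+Y)\cM+C_\kappa t^{-1}\tilde B .
\end{align}
By Lemma \ref{ell}, this bounds $\cM$ once $\kappa$ and $\varepsilon_1$ are small. If $\Ga$ contains $\pa_t$, then \eqref{claim}
follows from
\begin{align}\label{dt}
\pa_t=t^{-1}(S-\rho\pa_1),
\end{align}
because $|\rho|\le2\kappa t$ on the support of $\zeta$. Otherwise $\Ga=Z^\al$ with $|\al|\le9$, and we induct on $|\al|$. We have
$\|\zeta n^\al\|\le CY\cM$. By \eqref{dt} and \eqref{weak}, both $\|\zeta\pa_tu_\al\|$ and $\|\zeta\pi_\al\|$ are bounded by the
right-hand side of \eqref{claim}. It remains to estimate $m=\|\zeta u_\al\|_\cH$.

Let $\psi=\zeta\tilde\psi$ with $\tilde\psi=u_\al-2(\zeta u_\al,\phi)\phi$. Since $(1-\zeta)\phi$ is exponentially small in $t$,
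\[
m^2\le2\bigl(H(\zeta u_\al),\psi\bigr),\qquad\|\psi\|_\cH\le2m,\qquad\|\tilde\psi\|\le C\tilde B .
\]
With $m'=m+C_\kappa t^{-1}\tilde B$ we get
\begin{align}\label{test}
\|\zeta\psi\|_\cH\le Cm',\qquad|(f,D_i(\zeta\psi))|\le C\|\zeta f\|\,m'\quad(i\ge1,\ f\in L^2).
\end{align}
Moving the derivative onto $\psi$ gives $|([H,\zeta]u_\al,\psi)|\le C_\kappa t^{-1}\tilde Bm'$. Let $\al^+=(\al_1,\al_2+1)$. By
\eqref{sys} and \eqref{dt},
\[
Hu_\al=-t^{-1}(\pi_{\al^+}-\pi_\al)+t^{-1}\rho\,\pa_1\pi_\al+h_{Z^\al}-\sum_{i\ge1}D_i^*n_i^\al .
\]
Pair this with $\zeta\psi$. The first term is estimated by \eqref{weak}. The second, after an integration by parts, is at most
$C\|\zeta\pi_\al\|m'$. For the last two we use \eqref{test}, noting that each $\cR$ can be written as
$\sum_{i,j\ge1}D_i^*c_{ij}D_j$ with bounded $c_{ij}$. Altogether
\[
m^2\le Cm'\Bigl((\kappa+Y)\cM+C_\kappa t^{-1}\tilde B+\sum_{|\al'|<|\al|}\|\zeta DZ^{\al'}u\|\Bigr),
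\]
and \eqref{claim} follows from the induction hypothesis and \eqref{coer}.

In \eqref{hG}, $\cR$ acts on functions $w$ of order at most $N-K$, and $r^2|\cR w|\lesssim|\pa_2^2w|+r^{-1}|\pa_1w|+|D_3w|$. In $\cI$
this is controlled by $\cM$, and in $\cW$ it is $O(t^{-1}e)$. This proves \eqref{i1}. The inequality
$r|f|^2\lesssim\sum_{k\le1}(\|\Omega^kf\|^2+\|\pa_1\Omega^kf\|^2)$, applied to $f=\zeta D\La u$, bounds the first term of \eqref{i2}
for $|\La|\le N-2K$. The second term is then bounded by \eqref{dt}.
\end{proof}

\begin{lem}[The weak norm]\label{B}
We have $\tilde B(t)\lesssim t^{2\delta}Y$.
\end{lem}
\begin{proof}
By \eqref{sys}, for a free wave $\psi$,
\[
\frac d{dt}\bigl[(\pi_\al,\psi)-(u_\al,\pa_t\psi)\bigr]=(h_{Z^\al},\psi)-(n_i^\al,D_i\psi).
\]
Integrate over $I$. By \eqref{i1} and \eqref{rage}, the first term contributes $O(\epsilon(\tau)\sup_I\tilde B)$. By \eqref{i2},
$\|n^\al\|_{L^2(\cI)}\lesssim Yt^{-1}\tilde B$, so the region $\cI$ contributes $O(Y\sup_I\tilde B)$. In $\cW$ the coefficient of
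$\pa_-\psi$ is $\Omega^{\al_1}(S+1)^{\al_2}\N_-$, and each of its terms contains a good derivative. So \eqref{c2} gives
\[
|n_i^\al D_i\psi|\lesssim t^{-\frac12}\q^{-\frac12}\bigl(g|D\psi|+e|T\psi|\bigr)+t^{-1}e|D\psi| .
\]
By Lemma \ref{ghost}, applied to both $u$ and $\psi$, the integral over $\cW_I$ is $O(\tau^\delta Y)$. Taking the supremum over
$\psi$, we find
\[
\sup_IB\le B(\tau)+C\bigl(\epsilon(\tau)+Y\bigr)\sup_IB+C\tau^\delta Y .
\]
For $t_0$ large and $\varepsilon_1$ small this gives $\sup_IB\le2^\delta B(\tau)+C\tau^\delta Y$. Also $B(t_0)\lesssim E(t_0)$, because
the data are supported in $|\rho|\le R$. Iterating over $\tau=2^kt_0$ completes the proof.
\end{proof}

Every term \eqref{prod} has a low factor. So Lemmas \ref{int} and \ref{B}, together with \eqref{c4} and Lemma \ref{ghost}, give for
$|\Ga|\le N-1$
\begin{align}\label{PG}
\|P\Ga u\|_{L^2(\cI)}\lesssim t^{2\delta-1}Y,\qquad\|P\Ga u\|_{L^2(I\times M)}\lesssim\tau^{2\delta-\frac12}Y .
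\end{align}

\section{Proof of Theorem \ref{thm:cat}}\label{s3}
We check the hypotheses of Theorem \ref{thm:main}. Direct differentiation gives $\pa_\rho\mathbf n=-r^{-2}\pa_\rho X$ and
$\pa_\theta\mathbf n=r^{-2}\pa_\theta X$. Hence, with $p=Du$, the metric induced by \eqref{Phi} is
\[
-(dt+\mu\,du)^2+(1-p_3)^2d\rho^2+(1+p_3)^2r^2d\theta^2+du^2 .
\]
Its volume element is $L(Du)\,r\,dt\,d\rho\,d\theta$, where
\[
L(p)^2=(1-p_3^2)^2\bigl[(1+\mu p_0)^2-p_0^2\bigr]+(1+p_3)^2p_1^2+(1-p_3)^2p_2^2 .
\]
For small $Du$ the direction $(\mu,\mathbf n)$ is transversal to $\Phi$. So the mean curvature vanishes exactly when $u$ solves the
Euler--Lagrange equation of $L$. Taylor expansion gives
\[
L=1+\mu p_0+\tfrac12Q(p)-p_3^2+\N(p),\qquad\N(p)=O(|p|^3).
\]
The first two terms do not affect the equation, which is therefore \eqref{eq} with $V=-2r^{-4}$. The function $\N$ is even in $p_1$.
For $p_3=0$ we have $L^2=(1+\mu p_0)^2+Q$, so that
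\[
\N=Q\,\Bigl(\frac1{L+1+\mu p_0}-\frac12\Bigr).
\]
This is \eqref{null}.

For \eqref{spec} we use the classical transfer to the sphere by the Gauss map \cite{FC}, as in the proof of Lemma \ref{free}. It gives
\[
(Hw,w)=\int_{\mathbb S^2}\bigl(|\na w|^2-2w^2\bigr),
\]
and it turns $\iota$ into the antipodal map. The invariant functions are spanned by the spherical harmonics of even degree, on which
$-\Delta_{\mathbb S^2}$ has the eigenvalues $0,6,20,\dots$ So on $\cS$ the form has index one and no kernel. Thus \eqref{spec} holds, with
exactly one negative eigenvalue, and Theorem \ref{thm:main} applies. Since $Du$ stays small, $\Phi$ remains a timelike immersion.
\qed

\section{Proof of Theorem \ref{thm:main}}\label{s4}
We assume $|a|\le C_1\varepsilon$, where $C_1$ is fixed below independently of $t_0$. We use the standard local theory \cite{Ho}: a smooth
solution exists, depends continuously on the data, and continues as long as $E$ stays small. At most ten fields $S$ occur in $E$, so the
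local theory also gives
\begin{align}\label{start}
E(t)\lesssim\eta\qquad\text{for }t_0\le t\le t_0+1 .
\end{align}
Assume \eqref{boot}. Let $v=\Ga u$ with $\Ga=\pa_t^lZ^\al$ and $|\Ga|\le N$, and let $I$ have length at least $1$. By \eqref{div},
\begin{align}\label{id}
\cE[v](\tau')-\cE[v](\tau)=\iint_{I\times M}\Bigl(h_\Ga\pa_tv+F_\Ga\pa_tv+\tfrac12(\pa_t\N_{ij})D_ivD_jv\Bigr).
\end{align}

\noindent\textbf{Notation}. Adapting a convention of \cite{CLX}, we write $\OK$ for any quantity that is $O(\tau^{-\gamma/2}Y^2)$. We shall show
that the right-hand side of \eqref{id} is $\OK$.

\subsection{The linear terms}
By \eqref{PG} and Lemma \ref{LED},
\begin{align}\label{led2}
\|r^{-2}\pa_t\Ga'u\|_{L^2(I\times M)}\lesssim\tau^{\frac12-\gamma}Y\qquad\text{for }|\Ga'|\le N-2 .
\end{align}
By \eqref{i1} and Lemma \ref{B}, $\|r^2h_\Ga\|_{L^2(I\times M)}\lesssim\tau^{2\delta-1/2}Y$. By \eqref{hG}, up to $K-1$ time derivatives of
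$r^2h_\Ga$ are bounded in $L^2(M)$ by $E$, so $\|r^2h_\Ga\|_{H^{K-1}(I;L^2)}\lesssim\tau^{1/2}Y$. Interpolation in $t$ gives
\begin{align}\label{interp}
\|r^2h_\Ga\|_{H^2(I;L^2)}\lesssim\tau^{-\frac12+2\delta+\frac2{K-1}}Y\le\tau^{-\frac12+\frac\gamma2}Y .
\end{align}
If $|\Ga|\le N-2$, then \eqref{led2} and \eqref{interp} show that $\iint h_\Ga\pa_tv=\OK$. Otherwise $l\ge N-1-10K\ge2$, so that
$v=\pa_t^2\Ga'u$ with $|\Ga'|\le N-2$. Two integrations by parts in time give
\[
\int_I(h_\Ga,\pa_tv)\,dt=\Bigl[(h_\Ga,\pa_t^2\Ga'u)-(\pa_th_\Ga,\pa_t\Ga'u)\Bigr]_\tau^{\tau'}
+\int_I(\pa_t^2h_\Ga,\pa_t\Ga'u)\,dt .
\]
The boundary terms are $\OK$ by \eqref{interp} and the embedding $H^2(I)\subset C^1(I)$. The integral is $\OK$ as before.

\subsection{The nonlinear terms in $\cI$}
Consider a term \eqref{prod} of $F_\Ga$. Its highest factor has order at most $N$. If that order is at most $N-K+1$, then \eqref{i1},
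\eqref{i2} and Lemma \ref{B} bound the term in $L^2(\cI)$ by $t^{4\delta-2}Y^2$. Otherwise the highest factor carries all of $Z^\al$. It does
not carry all of $\Ga$, so some low factor contains $\pa_t$. That factor is $O(t^{2\delta-3/2}Y)$ by \eqref{i2}, and so is $\pa_t\N_{ij}$.
Hence $\cI$ contributes $O(\tau^{2\delta-1/2}Y^2)=\OK$.

\subsection{The nonlinear terms in $\cW$}
By Lemma \ref{ghost},
\begin{align}\label{err}
\iint_{\cW_I}\bigl(t^{-\frac12}\q^{-\frac32}g^2+t^{-1}\q^{-1}ge+t^{-\frac32}e^2\bigr)\lesssim\tau^{-\frac12}Y^2 .
\end{align}
So the remainders in \eqref{s1} and \eqref{s2e} are $\OK$. Write $\pa_tv=\frac12(\pa_+v+\pa_-v)$. The terms $\sigma\,\pa_+w\,\pa_+v$ are $\OK$
by \eqref{err}. Where $\zeta\ne0$ we have $\sigma=O(t^{-2})$, so we may replace $\sigma$ by $(1-\zeta)\sigma$, which still satisfies
\eqref{sigma}. We are left with finitely many terms
\begin{align}\label{mainpiece}
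\iint_{I\times M}\sigma\,\pa_+w\,\pa_-v,\qquad w=\La'u,\quad|\La'|\le N,\quad\sigma=0\text{ on }\cI .
\end{align}
These form the main piece, and we show in Section \ref{s5} that they are $\OK$.

For $t\ge t_0+1$, divide $[t_0,t]$ into intervals $I$ with $2\tau\le\tau'\le4\tau$, or use a single interval if $t\le4t_0$. Summing \eqref{id}
and using \eqref{start}, we obtain for all $t\le t_*$
\begin{align}\label{Ebound}
|\cE[\Ga u](t)|\lesssim\eta^2+t_0^{-\frac\gamma2}Y^2,\qquad|\Ga|\le N .
\end{align}

\subsection{The unstable mode}
If $\phi=0$, put $b_+=0$ and go to \eqref{close}. Otherwise let $c_\Ga=(\Ga u,\phi)$. By \eqref{PG} and the decay of $\phi$,
\begin{align}\label{ode}
\ddot c_\Ga=\lambda^2c_\Ga+O(t^{2\delta-1}Y),\qquad|\Ga|\le N-1 .
\end{align}
For $c=c_{S^{10}}$ put $b_\pm=\dot c\pm\lambda c$. Then
\begin{align}\label{bpm}
\dot b_\pm=\pm\lambda b_\pm+O(t^{2\delta-1}Y),
\end{align}
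and in particular $|b_-|\lesssim\eta+t_0^{2\delta-1}Y$. If $\Ga$ contains $\Omega$, then $c_\Ga=0$. If $\Ga=\pa_t^lS^k$, then \eqref{ode} reduces the
estimate of $c_\Ga$ to the case $l\le1$. In that case $c_\Ga=O(t^{2\delta-1}Y)$ for $k\le9$, by \eqref{i1}, and $c_\Ga$ is a combination of $b_\pm$ for
$k=10$. Thus
\[
|c_\Ga|\lesssim|b_+|+\eta+t_0^{2\delta-1}Y,\qquad|\Ga|\le N .
\]
Combining this with \eqref{coer}, \eqref{en}, \eqref{Ebound} and Lemma \ref{ell}, we get
\begin{align}\label{close}
E(t)^2\lesssim\eta^2+b_+(t)^2+t_0^{-\frac\gamma2}Y^2 .
\end{align}
The implied constant does not depend on $t_0$. So for $t_0$ large and then $\varepsilon$ small, a continuity argument shows that the solution
exists and satisfies $Y\le C_2\eta<\varepsilon_1$ for as long as $|b_+|\le\eta$. Here $C_2$ is independent of $t_0$. If $\phi=0$, this gives a global
solution with $a=0$.

\subsection{The choice of $a$}
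Let $\phi\ne0$ and $\varepsilon>0$. At $t=t_0$ the leading part of $S^{10}$ is $t_0^{10}\pa_t^{10}$, and
$\frac{d^2}{dt^2}(u,\phi)=\lambda^2(u,\phi)$ up to nonlinear terms. Therefore
\[
b_+(t_0)=t_0^{10}\Bigl(\lambda^{10}(\chi,\phi)\,a+O\bigl(\varepsilon+t_0^{-1}|a|+a^2\bigr)\Bigr).
\]
Since $(\chi,\phi)>0$, we can fix $C_1$ so that $\pm b_+(t_0)>\eta$ when $a=\pm C_1\varepsilon$. Let $A_\pm$ be the set of
$a\in[-C_1\varepsilon,C_1\varepsilon]$ for which $|b_+|\ge\eta$ at some time, with $\pm b_+>0$ at the first such time. If $|b_+|=\eta$ at that time, then
\eqref{bpm} gives
\[
\frac d{dt}|b_+|\ge\bigl(\lambda-CC_2t_0^{2\delta-1}\bigr)\eta>0
\]
for $t_0$ large. By continuous dependence, $A_+$ and $A_-$ are relatively open. They are disjoint and nonempty, so some $a$ lies in neither. For
this $a$ we have $|b_+|<\eta$ for all time. The solution is global and $E\le C_2t_0^{10}\varepsilon$, which is \eqref{bound}.

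The bounds on $Du$ in \eqref{decay} follow from \eqref{c2}, \eqref{i2} and Lemma \ref{B}. In $\cI$, integrating $\pa_1u$ from $\rho=0$, where $u=D_3u$,
gives $|u|\lesssim r^{1/2}t^{2\delta-1}Y$. In $\cW$, the bound on $u$ follows from \eqref{sob} with $s=0$ and \eqref{weak}.

\subsection{Uniqueness and Lipschitz dependence of $a$}
We return to the original time variable, and constants may now depend on $t_0$. Let $\phi\ne0$, and let $u,u'$ be two global solutions that satisfy
\eqref{bound} with a small right-hand side, at most $C\varepsilon$. Their difference $w$ solves $Pw=-D_i^*(m_{ij}D_jw)$, where $m$ is symmetric and
$|m|+|\pa_tm|\lesssim\varepsilon$. Define $\cE[w]$ as in \eqref{en} with $m_{ij}$ in place of $\N_{ij}$, and put
$d_\pm=(\pa_tw-m_{0j}D_jw\pm\lambda w,\phi)$. Then
\[
\Bigl|\frac d{dt}\cE[w]\Bigr|\lesssim\varepsilon\|Dw\|^2,\qquad|\dot d_\pm\mp\lambda d_\pm|\lesssim\varepsilon\|Dw\|,\qquad
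\|Dw\|^2\le C\cE[w]+C'(d_+^2+d_-^2).
\]
The number $U=\sup_te^{-\lambda t/2}\|Dw(t)\|$ is finite. Integrating the equation for $d_+$ from $t=\infty$ gives
$|d_+(t)|\lesssim\varepsilon Ue^{\lambda t/2}$. Integrating the other two from $t=0$ then gives $U^2\lesssim\|Dw(0)\|^2+\varepsilon U^2$. Hence
$|d_+(0)|\lesssim\varepsilon\|Dw(0)\|$. Since $(\chi,\phi)>0$, this yields
\[
|a-a'|\lesssim\|f_0-f_0'\|_{H^1}+\|f_1-f_1'\|_{L^2}.
\]

\section{Estimate of the main piece}\label{s5}
It remains to show that \eqref{mainpiece} is $\OK$. The argument is the normal form of \cite{CLX}. We apply it to two different functions $w$ and $v$, and we
use the equation for $v$ in divergence form, so that no derivative is lost.

Put $\varphi=\sigma w$, which is supported in $\cW$. Since $|w|\le\q e$, \eqref{sigma} gives
\begin{align}\label{phi}
|\varphi|\lesssim t^{-\frac12}\q^{-\frac12}e,\qquad|D\varphi|\lesssim t^{-\frac12}\q^{-\frac32}e,\qquad
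|T\varphi|\lesssim t^{-\frac12}\q^{-\frac32}g+t^{-\frac32}e .
\end{align}
We have $\sigma\pa_+w=\pa_+\varphi-w\,\pa_+\sigma$ and $|w\,\pa_+\sigma|\lesssim t^{-3/2}e$. So by \eqref{err} it is enough to treat
$\iint\pa_+\varphi\,\pa_-v$. The volume element is $r\,d\rho\,d\theta\,dt$, and integration by parts in $\pa_+$ gives
\[
\iint\pa_+\varphi\,\pa_-v=\Bigl[(\varphi,\pa_-v)\Bigr]_\tau^{\tau'}-\iint\varphi\,\pa_+\pa_-v-\iint|\rho|r^{-2}\varphi\,\pa_-v .
\]
By \eqref{phi}, the first and third terms are $O(\tau^{-1/2}Y^2)$. In the second we insert \eqref{pm}, in the form
\[
\pa_+\pa_-v=\bP v+\pa_2^2v-D_i^*\bigl(\N_{ij}(Du)D_jv\bigr)+O(t^{-1}e).
\]
The last term is $\OK$ by \eqref{phi} and \eqref{err}. We estimate the other three in turn.

\smallskip
\texttt{Estimate of $\iint\varphi\,\bP v$}. By \eqref{com} and \eqref{s1}, $|\bP v|\lesssim t^{-1/2}\q^{-1}g+t^{-1}e$ in $\cW$. Hence
\[
|\varphi\,\bP v|\lesssim t^{-1}\q^{-1}ge+t^{-\frac32}e^2,
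\]
and the integral is $\OK$ by \eqref{err}.

\smallskip
\texttt{Estimate of $\iint\varphi\,\pa_2^2v$}. After an integration by parts in $\theta$, both factors carry a good derivative, and
\[
|\pa_2\varphi\,\pa_2v|\lesssim t^{-\frac12}\q^{-\frac32}g^2+t^{-\frac32}e^2 .
\]
This is $\OK$ by \eqref{err}.

\smallskip
\texttt{Estimate of $\iint\varphi\,D_i^*(\N_{ij}D_jv)$}. Move $D_i^*$ onto $\varphi$. For $i=0$ this produces the boundary terms $(\varphi,\N_{0j}D_jv)$, which are
$O(\tau^{-1}Y^2)$. By \eqref{s3e} and \eqref{phi}, the remaining integrand satisfies
\begin{align*}
|\N_{ij}D_i\varphi\,D_jv|&\lesssim t^{-\frac12}\bigl(|T\varphi|\,e+|D\varphi|\,g\bigr)+t^{-1}|D\varphi|\,e\\
&\lesssim t^{-1}\q^{-\frac32}ge+t^{-\frac32}e^2,
\end{align*}
and \eqref{err} applies once more.

\smallskip
So \eqref{mainpiece} is $O(\tau^{-1/2}Y^2)$, and the proof of Theorem \ref{thm:main} is complete. \qed

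\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I,
\emph{Invent. Math.} 145 (2001), 597--618.

\bibitem{BH} M. Bordemann and J. Hoppe, The dynamics of relativistic membranes. Reduction to 2-dimensional fluid dynamics,
\emph{Phys. Lett. B} 317 (1993), 315--320.

\bibitem{Br} S. Brendle, Hypersurfaces in Minkowski space with vanishing mean curvature,
\emph{Comm. Pure Appl. Math.} 55 (2002), 1249--1279.

\bibitem{CLM} Y. Cai, Z. Lei and N. Masmoudi, Global well-posedness for 2D nonlinear wave equations without compact support,
\emph{J. Math. Pures Appl.} 114 (2018), 211--234.

\bibitem{CLX} X. Cheng, D. Li and J. Xu, Uniform boundedness of highest norm for 2D quasilinear wave,
arXiv preprint, April 2021.

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations,
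\emph{Rev. Mat. Iberoam.} 27 (2011), 273--302.

\bibitem{Da} K. Datchev, Quantitative limiting absorption principle in the semiclassical limit,
\emph{Geom. Funct. Anal.} 24 (2014), 740--747.

\bibitem{DLL} S. Dong, P. G. LeFloch and Z. Lei, The top-order energy of quasilinear wave equations in two space dimensions is uniformly bounded,
arXiv:2103.07867.

\bibitem{DKSW} R. Donninger, J. Krieger, J. Szeftel and W. Wong, Codimension one stability of the catenoid under the vanishing mean curvature flow in Minkowski space,
\emph{Duke Math. J.} 165 (2016), 723--791.

\bibitem{FC} D. Fischer-Colbrie, On complete minimal surfaces with finite Morse index in three manifolds,
\emph{Invent. Math.} 82 (1985), 121--132.

\bibitem{Ho} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{HY} F. Hou and H. Yin, Almost global solutions of 2-D quadratic quasilinear wave equations in exterior domains without the second null condition,
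arXiv:2611.01471.

\bibitem{HYY1} F. Hou, H. Yin and M. Yuan, Global smooth solutions of 2-D quadratic quasilinear wave equations with null conditions in exterior domains,
arXiv:2411.06984.

\bibitem{HYY2} F. Hou, H. Yin and M. Yuan, Global smooth solutions of 2-D quadratically quasilinear wave equations with null conditions in exterior domains, II,
arXiv:2508.03348.

\bibitem{KSS} M. Keel, H. Smith and C. Sogge, Almost global existence for quasilinear wave equations in three space dimensions,
\emph{J. Amer. Math. Soc.} 17 (2004), 109--153.

\bibitem{KS} S. Klainerman and T. Sideris, On almost global existence for nonrelativistic wave equations in 3D,
\emph{Comm. Pure Appl. Math.} 49 (1996), 307--321.

\bibitem{KL} J. Krieger and H. Lindblad, On stability of the catenoid under vanishing mean curvature flow on Minkowski space,
\emph{Dyn. Partial Differ. Equ.} 9 (2012), 89--119.

\bibitem{Li} D. Li, Uniform estimates for 2D quasilinear wave, arXiv:2106.06419.

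\bibitem{Lin} H. Lindblad, A remark on global existence for small initial data of the minimal surface equation in Minkowskian space time,
\emph{Proc. Amer. Math. Soc.} 132 (2004), 1095--1102.

\bibitem{LOS} J. L\"uhrmann, S.-J. Oh and S. Shahshahani, Stability of the catenoid for the hyperbolic vanishing mean curvature equation outside symmetry,
arXiv:2212.05620.

\bibitem{MS} J. Metcalfe and C. Sogge, Hyperbolic trapped rays and global existence of quasilinear wave equations,
\emph{Invent. Math.} 159 (2005), 75--117.

\bibitem{OS} S.-J. Oh and S. Shahshahani, Stability of the 3-dimensional catenoid for the hyperbolic vanishing mean curvature equation,
arXiv:2409.05968.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.

\bibitem{Ta} N. Tang, Stability of the catenoid for the hyperbolic vanishing mean curvature equation in 4 spatial dimensions,
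arXiv preprint, 2024.

\bibitem{WY} C. Wang and X. Yu, Global existence of null-form wave equations on small asymptotically Euclidean manifolds,
arXiv:1207.5218.

\bibitem{Ya} S. Yang, On the quasilinear wave equations in time dependent inhomogeneous media, arXiv:1312.7264.

\end{thebibliography}

\end{document}
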